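\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\xc}{\mathrm{xc}}
\newcommand{\xcp}{\mathrm{xc}_{\mathrm{psd}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bone}{\mathbf{1}}

\title{The Exact Bipartite Matching Polytope Has\\ Binomial Extension Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the convex hull of the perfect matchings with exactly $k\le n/2$ red edges in a red--blue bipartite graph with $n$ vertices on each side. Guessing the left endpoints of the red edges gives a linear extended formulation of size $n^2\binom nk$. Jia, Svensson, and Yuan proved a worst-case lower bound of $2^{\Omega(k)}$. We show that guessing is essentially optimal for all $k=o(n)$: every linear formulation has size at least $\binom nk^{1-o(1)}$. For fixed $k$, the optimal size is $n^{k+2}$ up to logarithmic factors. We also show that semidefinite formulations need size $\binom nk^{1-o(1)}$ when $k=n^{o(1)}$, and size $\binom nk^{\Omega(1)}$ for every $k$.
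\end{abstract}

\section{Introduction}

In the \emph{exact perfect matching} problem of Papadimitriou and Yannakakis~\cite{PY}, the edges of a graph are red or blue, and one looks for a perfect matching with a prescribed number $k$ of red edges. It has long had an efficient randomized algorithm~\cite{MVV}, and a recent preprint announces a deterministic one for bipartite graphs~\cite{Du}. Its polyhedral behavior is quite different. Bipartite perfect matchings are described by a small linear program, but Jia, Svensson, and Yuan~\cite{JSY} showed that prescribing the number of red edges destroys this property. This paper asks how expensive that one constraint is, as a function of $k$.

Let $G_n$ be the bipartite graph with sides $U$ and $V$ of size $n$ in which every $u\in U$ and $v\in V$ are joined by one red and one blue edge. Let $P_{n,k}$ be the convex hull of its perfect matchings with exactly $k$ red edges. Every other bipartite instance of this size gives a face of $P_{n,k}$. By exchanging the colors we may assume $k\le n/2$.

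Once we fix the $k$ vertices of $U$ that use red edges, what remains is an ordinary bipartite matching polytope. Balas's formulation for a union of polytopes~\cite{Balas} therefore gives
\begin{equation}\label{eq:upper}
\xcp(P_{n,k})\le \xc(P_{n,k})\le n^2\binom nk ,
\end{equation}
where $\xc$ and $\xcp$ denote linear and semidefinite extension complexity. The main theorem of~\cite{JSY} gives $\xc(P_{n,k})=2^{\Omega(n)}$ for $k=\Omega(n)$, and hence $2^{\Omega(k)}$ in general. To our knowledge this was the best known dependence on $k$. It leaves room for formulations of size $2^{O(k)}\mathrm{poly}(n)$, which do exist for matchings with $k$ edges in total~\cite{KPT}. Our main result is that the exponent in~\eqref{eq:upper} is optimal throughout the sublinear range.

\begin{theorem}\label{thm:lp}
For every $\epsilon>0$ there is $\delta>0$ such that $\xc(P_{n,k})\ge\binom nk^{1-\epsilon}$ whenever $1\le k\le\delta n$. In particular, $\xc(P_{n,k})=\binom nk^{1+o(1)}$ if $k\to\infty$ and $k=o(n)$.
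\end{theorem}

For small $k$ even the factor $n^2$ in~\eqref{eq:upper} is needed, and semidefinite programs save very little.

\begin{theorem}\label{thm:small}
There is an absolute constant $C$ such that for all $1\le k\le n/2$,
\[
\xc(P_{n,k})\ge\left(\frac{n}{(2k)^C\ln n}\right)^{k+2}
\qquad\text{and}\qquad
\xcp(P_{n,k})\ge\frac1n\left(\frac{n}{(2k)^C\ln n}\right)^{k+1}.
\]
In particular, $\xc(P_{n,k})=\widetilde\Theta(n^{k+2})$ for fixed $k$, and $\xcp(P_{n,k})\ge\binom nk^{1-o(1)}$ for $k=n^{o(1)}$.
\end{theorem}

Finally, we determine the logarithm of both complexities up to a constant factor for every $k$. Let $P_{G_n}$ be the convex hull of the perfect matchings of $G_n$ with an odd number of red edges.

\begin{theorem}\label{thm:sdp}
There is an absolute constant $c>0$ such that $\xcp(P_{n,k})\ge\binom nk^{c}$ for all $1\le k\le n-1$. Moreover, $\xcp(P_{G_n})=2^{\Omega(n)}$.
\end{theorem}

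\begin{remark}
The first bound of Theorem~\ref{thm:small} holds for the rectangle covering number. In contrast, $O(n^4)$ rectangles suffice for the perfect matching polytope~\cite{Yan} and for the inequalities used in~\cite{JSY}.
\end{remark}

\begin{remark}
We do not determine the constant in the exponent for linear programs when $k=\Theta(n)$, or for semidefinite programs when $k\ge n^{\Omega(1)}$. In particular, we leave open whether $\xc(P_{n,n/2})=2^{n-o(n)}$.
\end{remark}

\paragraph{Further related work.}
The proof in~\cite{JSY} builds on Rothvoss's bound for the matching polytope~\cite{Rot}. Sinha~\cite{Sinha} proved a bound of the form $\binom{n}{\Omega(1/\epsilon)}$ for $(1+\epsilon)$-approximations of that polytope. N\"agele, N\"obel, and Zenklusen~\cite{NNZ} showed that the inequalities of~\cite{JSY} do not describe $P_{G_n}$.

Lower bounds that pass from factorizations to low-degree certificates were developed in~\cite{CLRS,GLMWZ,KMR} for the non-negative case and in~\cite{LRS} for the semidefinite case; see~\cite{KL,BI} for recent exponential bounds. The closest such work is OpenAI's proof that the perfect matching polytope of $K_n$ has exponential semidefinite extension complexity~\cite{OAI}. We take from it the scheme of averaging over one cell of vertices at a time while controlling a weighted Gram matrix. Our proof of Theorem~\ref{thm:sdp} adapts its expander construction to the bipartite setting. Theorems~\ref{thm:lp} and~\ref{thm:small} need different hard instances, and an averaging step that loses nothing in the exponent.

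\subsection{Proof Overview}

Our inequalities come from labeling the vertices by the points of a cycle of length $Q$. Red edges should move one step forward, blue edges should stay in place, and we charge for moving backward. If $Q=k+1$, then some position on the cycle is crossed by no red edge. The slack can be read off at that position, but to be sure that a position is free one has to inspect all $k$ red edges. Each inspection should cost a factor of about $n$ in the size of a formulation. There are three difficulties in making this precise.

The first is to charge the full factor. In Section~\ref{sec:lift} we replace each cell of a small instance by $q$ copies. We show that a factorization of size somewhat below $q^{d+1}$ yields an approximate certificate that inspects only $d$ cells. The key estimate is a martingale inequality for matrix square roots, in a Schatten norm close to the Frobenius norm.

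The second is that cells have to be labeled independently, whereas our inequalities need a global balance between the labels on $U$ and on $V$. We handle this with a \emph{mixer}. This is a layered network that enforces balance by local conditions, and in which inspecting a cell reveals only one original label. Theorem~\ref{thm:small} then reduces to two degree bounds, proved in Section~\ref{sec:small}.

The third is that a mixer has $\mathrm{poly}(k)$ vertices, which is too many when $k$ is nearly linear. In Section~\ref{sec:lp} we prove a robust bound for a constant number of red edges, and then add up the cost over $\Theta(k)$ blocks by an information argument. Section~\ref{sec:sdp} proves Theorem~\ref{thm:sdp}.

\section{Preliminaries}

For a polytope $P$, $\xc(P)$ is the least number of facets of a polytope that projects onto $P$. Similarly, $\xcp(P)$ is the least $r$ such that $P$ is an affine image of an affine section of the cone of real $r\times r$ positive semidefinite (psd) matrices. Neither increases on passing to a face. As observed in~\cite{JSY}, fixing some edges shows that
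\begin{equation}\label{eq:face}
P_{n',k'}\text{ is isomorphic to a face of }P_{n,k}\quad\text{if }k'\le k\text{ and }n'-k'\le n-k .
\end{equation}

\begin{fact}[\cite{Yan,GPT}]\label{fact:fac}
Let $\dim P\ge1$, and let $S(L,M)$ be the slack of the vertex $M$ in the inequality $L$, for some finite family of valid inequalities. Then $S$ is a sum of $\xc(P)$ matrices $a(L)b(M)$ with $a,b\ge0$. Also, $S(L,M)=\tr(A(L)B(M))$ for some psd matrices $A(L),B(M)$ of order $\xcp(P)$.
\end{fact}

A vector-valued function on a subset of a product set has \emph{degree at most $d$} if it is a sum of functions that each depend on at most $d$ coordinates. It is a \emph{conical $d$-junta} if the summands can be taken real and non-negative. For a function $g$ of independent variables we use the orthogonal Efron--Stein decomposition $g=\sum_I g_I$. Here $g_I$ depends only on the variables in $I$ and has mean zero in each of them. If $g$ has degree at most $d$, then $g_I=0$ for $|I|>d$.

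For a random matrix $X$ and $p\ge1$ we write $\|X\|_p=(\bE\tr|X|^p)^{1/p}$, where $|X|=(X^\top X)^{1/2}$. This is a norm, and it does not increase on passing to a submatrix. We need the Birman--Koplienko--Solomyak inequality.

\begin{fact}[see \cite{Ando}]\label{fact:ando}
For psd matrices $E,F$, for $0<\theta\le1$, and in every unitarily invariant norm, the norm of $E^\theta-F^\theta$ is at most the norm of $|E-F|^\theta$.
\end{fact}

We also use a standard consequence of Markov's inequality for polynomials, as in~\cite{NS}.

\begin{fact}\label{fact:markov}
Let $P$ be a polynomial of degree at most $k$ with values in a Euclidean space, and let $T\ge4k^2$. If $\|P(t)\|\le\beta$ for $t=1,\dots,T$, then $\|P'(t)\|\le4k^2\beta/T$ on $[0,T]$.
\end{fact}

Indeed, let $\beta'$ be the maximum of $\|P\|$ on $[0,T]$. Markov's inequality gives $\|P'\|\le2k^2\beta'/T\le\beta'/2$ there. Hence $\beta'\le\beta+\beta'/2$.

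\section{Relaxation of the Polytope}\label{sec:relax}

Fix $Q\ge2$ and suppose that $k\equiv-1\pmod Q$. Write an edge as $(u,v,c)$, with $c=1$ for red and $c=0$ for blue. A labeling $L:U\cup V\to\bZ_Q$ is \emph{balanced} if each label occurs equally often on $U$ and on $V$. Its \emph{histogram} is the list of these multiplicities. Define
\[
\cost_L(u,v,c):=(L(u)+c-L(v))\bmod Q\ \in\{0,\dots,Q-1\}.
\]

\begin{claim}
If $L$ is balanced and $M$ is a perfect matching with $k$ red edges, then
\[
S(L,M):=\frac{1}{Q}\Big(\sum_{e\in M}\cost_L(e)-(Q-1)\Big)
\]
is an integer between $0$ and $n$.
\end{claim}
\begin{proof}
The labels cancel modulo $Q$. So the total cost is a non-negative integer congruent to $k$, and hence to $Q-1$. It is at most $Qn$.
\end{proof}

Thus $S=S_{n,k}$ is a slack matrix of valid inequalities for $P_{n,k}$. These are cuts of Gomory's type~\cite{Gomory}. For $Q=2$, complementing the labels on $V$ turns them into label constraints of~\cite{JSY}, which are valid for $P_{G_n}$. We mostly use four kinds of edges.
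\begin{center}
\begin{tabular}{l|c|c|c}
name & color & $(L(u),L(v))$ & cost\\\hline
\emph{flat} & blue & $(h,h)$ & $0$\\
\emph{step} at position $h$ & red & $(h,h+1)$ & $0$\\
\emph{drop} at position $h$ & blue & $(h+1,h)$ & $1$\\
\emph{idle} & red & $(0,0)$ & $1$
\end{tabular}
\end{center}
Suppose that all edges of a perfect matching are of these kinds. Then the labeling is balanced exactly when the number of steps minus the number of drops is the same at every position.

\section{From Factorizations to Low Degree}\label{sec:lift}

In this section we state and prove the three lemmas used in the rest of the paper.

\subsection{Systems and Their Blow-ups}

A \emph{system} consists of the following data.
\begin{itemize}
\item There are $N$ disjoint \emph{cells}, each with $\Delta$ left and $\Delta$ right vertices.
\item There is a perfect matching $M_0$ of their union, with $k$ red edges.
\item Cell $j$ has a non-empty set $Z_j$ of at most $s$ \emph{states}. Each state specifies a balanced labeling of the cell. Different states may specify the same labeling.
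\end{itemize}
For $z\in Z:=\prod_jZ_j$, let $f(z)$ be the slack of $M_0$ under the labeling specified by $z$. We also use a symbol $0\notin Z_j$, which specifies the all-zero labeling. For each state $\zeta$, fix a blue perfect matching of its cell that is flat under $\zeta$. It exists by balance, and it is also flat under $0$.

The \emph{blow-up} has $q\ge3$ copies of each cell, and so $n=qN\Delta$ vertices on each side. We make the following choices independently for each cell $j$. Select a copy $i\in[q]$ uniformly. For each $t\in[q]$, independently choose $\zeta_t\in Z_j$ uniformly and then $\ell_t\in\{0,\zeta_t\}$ uniformly. Record
\[
y_j=\big(i,\ (\zeta_t)_{t\ne i},\ (\ell_t)_{t<i}\big).
\]
This distribution is modeled on the hard distribution for set disjointness~\cite{Raz}.

Write $y=(y_1,\dots,y_N)$, and let $\ell$ be the tuple of all $N$ strings $(\ell_t)_{t\in[q]}$. The matching $M(y)$ consists of $M_0$ on the selected copies, and the matching fixed for $\zeta_t$ on every other copy $t$. Let $L(y,z)$ be obtained from $\ell$ by overwriting the selected entry of each cell $j$ with $z_j$. It specifies a balanced labeling under which all edges of $M(y)$ outside the selected copies are flat. Hence
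\begin{equation}\label{eq:pattern}
S(L(y,z),M(y))=f(z)\qquad(z\in Z).
\end{equation}
For a function $A$ of the strings, put $A_y(z)=\bE[A(L(y,z))\mid y]$. Norms of $A$ itself refer to $A(\ell)$.

For $1<p\le2$ put $\gamma=\big(4s/((p-1)q)\big)^{1/(2p)}$. Since $1/p\ge2-p$,
\begin{equation}\label{eq:gamma}
\gamma^2\le\frac{4es\ln q}{q}\qquad\text{when }p=1+\frac1{\ln q}.
\end{equation}

\begin{lemma}\label{lem:psd}
Suppose that $S_{n,k}$ has a psd factorization of order $r$, where $n=qN\Delta$. Let $0\le d<N$ and $u=(d+1)/N$. Then there is a function $g$ on $Z$ of degree at most $d$, with values in a Euclidean space, such that
\[
\Big(\|g(z)\|-\sqrt{f(z)}\Big)^2\le nr\left(\frac{16e^6s^3\ln q}{u^4q}\right)^{d+1}\qquad(z\in Z).
\]
\end{lemma}

\begin{lemma}\label{lem:nonneg}
Let $a$ be a non-negative function of the strings, let $d\ge0$ and $1<p\le2$, and suppose that $\kappa:=12N^2s^3\gamma^2\le1$. Then there are conical $d$-juntas $J_y$ on $Z$ and numbers $\err_y\ge0$ such that
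\[
J_y(z)\le a_y(z)\le e\,J_y(z)+\err_y\quad(z\in Z),\qquad \|\err_y\|_p\le\kappa^{d+1}\|a\|_p .
\]
\end{lemma}

\begin{lemma}[Mixers]\label{lem:mixer}
Let $M^\circ$ be a matching with $K$ edges, $k$ of them red, and let $d\ge1$. There is a system with $d<N$ and $N,\Delta,s\le(QKd)^{O(1)}$, and for every balanced labeling $x$ of the $2K$ ends of $M^\circ$ a random $z(x)\in Z$, with the following properties.
\begin{itemize}
\item[(i)] We always have $f(z(x))=S(x,M^\circ)$. All outcomes $z(x)$, for all $x$, have the same histogram.
\item[(ii)] If $J$ is a conical $d$-junta on $Z$, then $x\mapsto\bE J(z(x))$ is a conical $d$-junta.
\item[(iii)] If $g$ has degree at most $d$ on $Z$, then some Euclidean-valued function $G$ of degree at most $d$ in $x$ satisfies $\frac14\bE\|g(z(x))\|^2\le\|G(x)\|^2\le\bE\|g(z(x))\|^2$.
\end{itemize}
\end{lemma}

The randomness in $z(x)$ is always taken independent of the randomness in the blow-up.

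\subsection{A Single Cell}

\begin{claim}\label{clm:cell}
Let $N=1$ and let $A$ be psd-valued. Then $\|A_y(\ell_i)\|_p\le\|A\|_p$. Moreover, for every $z\in Z$,
\[
\|A_y(z)^{1/2}-A_y(0)^{1/2}\|_{2p}\le\gamma\|A^{1/2}\|_{2p},\qquad
\|A_y(0)^{1/2}\|_{2p}\le(1+\gamma)\|A^{1/2}\|_{2p}.
\]
\end{claim}
\begin{proof}
For $a,b\ge0$, the weighted AM--GM inequality gives $(2-p)a^p+2(p-1)(ab)^{p/2}\ge pab^{p-1}$. Equivalently,
\[
a^p-b^p-pb^{p-1}(a-b)\ge(p-1)(a^{p/2}-b^{p/2})^2 .
\]
Let $E,X$ be psd. Apply this to each pair of eigenvalues, and sum with the squared inner products of the eigenvectors as weights. We obtain
\[
\tr\big(E^p-X^p-pX^{p-1}(E-X)\big)\ge(p-1)\tr\big((E^{p/2}-X^{p/2})^2\big).
\]
Take $X=(E+F)/2$ and average with the same inequality for $F$. The linear terms cancel, and so
\begin{equation}\label{eq:convex}
\frac{\tr E^p+\tr F^p}2-\tr X^p\ \ge\ \frac{p-1}4\tr\big((E^{p/2}-F^{p/2})^2\big)\ \ge\ \frac{p-1}4\tr|E^{1/2}-F^{1/2}|^{2p}.
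\end{equation}
The last step is Fact~\ref{fact:ando} for $E^{p/2},F^{p/2}$ and $\theta=1/p$, in the Schatten $2p$-norm.

Consider the martingale $X_t=\bE[A(\ell)\mid\zeta,\ell_1,\dots,\ell_t]$. We have $X_i=A_y(\ell_i)$. Given $y$ and $\zeta_i$, this is $A_y(0)$ or $A_y(\zeta_i)$ with equal probability, and $X_{i-1}$ is their mean. By~\eqref{eq:convex}, the sequence $\bE\tr X_t^p$ is non-decreasing. It ends at $\|A\|_p^p$, which proves the first assertion. Since $i$ is uniform, telescoping gives
\[
\bE\tr|A_y(\zeta_i)^{1/2}-A_y(0)^{1/2}|^{2p}\le\frac{4}{(p-1)q}\|A\|_p^p .
\]
As $\zeta_i$ is uniform and independent of $y$, the second assertion follows. The same bound gives $\|X_i^{1/2}-A_y(0)^{1/2}\|_{2p}\le\gamma\|A^{1/2}\|_{2p}$, so the triangle inequality gives the third.
\end{proof}

Below, $\alpha$ denotes a tuple with $\alpha_j\in Z_j\cup\{0\}$, and $|\alpha|$ is its number of non-zero entries. We write $\alpha\preceq z$ if $\alpha_j\in\{0,z_j\}$ for all $j$.

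\subsection{Semidefinite Factorizations}

\begin{proof}[Proof of Lemma~\ref{lem:psd}]
Since $f\le n$, the function $g=0$ works if the bracket in the bound is at least $1$, or if $r>q^{d+1}$. Assume that neither holds. Take $p=1+1/\ln q$ and $\lambda=u/(2s\gamma)$. By~\eqref{eq:gamma}, $\lambda\ge\lambda u\ge1$.

We first rescale the factorization $S=\tr(AB)$ in a standard way (compare~\cite{BDP}). Restrict to the span of the ranges of the $A(L)$. Then apply a congruence so that $I$ has maximum determinant in their convex hull. First-order optimality gives $\tr A(L)\le r$. Also $\tr B(M)$ is an average of slacks, so $B(M)$ has operator norm at most $n$.

We process the cells in order. After $j$ cells we have matrices $F_\alpha$ with at most $r$ columns, indexed by the tuples $\alpha$ of length $j$. They depend on $y_1,\dots,y_j$ and on the strings of the remaining cells. Let $W_j$ be the horizontal concatenation of the matrices $\lambda^{|\alpha|}F_\alpha$, and put $F(z)=\sum_{\alpha\preceq z}F_\alpha$. The invariant is that $F(z)^\top F(z)$ equals $A$ averaged over the first $j$ cells, given $y_1,\dots,y_j$ and $z_1,\dots,z_j$. We start with $W_0=A^{1/2}$.

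To process cell $j$, regard $\Gamma=W_{j-1}^\top W_{j-1}$ as a function of the string of that cell, with all other variables fixed. Define
\[
W_j=\Big[\ \Gamma_{y_j}(0)^{1/2}\ \Big|\ \lambda\big(\Gamma_{y_j}(\zeta)^{1/2}-\Gamma_{y_j}(0)^{1/2}\big),\ \zeta\in Z_j\ \Big].
\]
The first block holds the tuples ending in $0$, and the block of $\zeta$ holds those ending in $\zeta$. We have $F(z_1,\dots,z_{j-1})=W_{j-1}Y$ for a non-random matrix $Y$. The new sum is then $F(z_1,\dots,z_j)=\Gamma_{y_j}(z_j)^{1/2}Y$. Its Gram matrix is $Y^\top\Gamma_{y_j}(z_j)Y$, so the invariant is preserved. By Claim~\ref{clm:cell},
\[
\|W_j\|_{2p}\le(1+\gamma+s\lambda\gamma)\|W_{j-1}\|_{2p}\le(1+u)\|W_{j-1}\|_{2p}.
\]
At the end we therefore have $F(z)^\top F(z)=A_y(z)$ and $\|F_\alpha\|_{2p}\le\lambda^{-|\alpha|}e^{d+1}\sqrt r$.

Work in the Euclidean space of matrix-valued functions of $y$, with the norm $\|\cdot\|_2$. By~\eqref{eq:pattern}, the vector $F(z)B(M(y))^{1/2}$ has norm $\sqrt{f(z)}$. Put
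\[
g(z)=\sum_{\alpha\preceq z,\ |\alpha|\le d}F_\alpha B(M(y))^{1/2}.
\]
This has degree at most $d$. Since $F_\alpha$ has rank at most $r\le q^{d+1}$, H\"older's inequality gives $\|F_\alpha\|_2\le r^{(p-1)/(2p)}\|F_\alpha\|_{2p}\le e^{(d+1)/2}\|F_\alpha\|_{2p}$. Moreover,
\[
\sum_{\alpha\preceq z,\ |\alpha|>d}\lambda^{-|\alpha|}\le(\lambda u)^{-(d+1)}(1+u)^N\le\Big(\frac{2es\gamma}{u^2}\Big)^{d+1}.
\]
Hence the sum of the omitted terms has squared norm at most $nr(4e^5s^2\gamma^2/u^4)^{d+1}$. Now apply~\eqref{eq:gamma}.
\end{proof}

\subsection{Non-negative Factorizations}

\begin{proof}[Proof of Lemma~\ref{lem:nonneg}]
Consider first a single cell $j$, with all other variables fixed. Put
\[
c_0=\min_{\zeta\in Z_j\cup\{0\}}a_y(\zeta),\qquad c_z=\max\{0,\ a_y(z)-(1+1/N)c_0\}\quad(z\in Z_j).
\]
Then $c_0+c_z\le a_y(z)\le(1+1/N)(c_0+c_z)$. Since $c_0\le a_y(\ell_i)$, Claim~\ref{clm:cell} gives $\|c_0\|_p\le\|a\|_p$. We also have
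\[
c_z\le(N+1)\Big(\sqrt{a_y(z)}-\sqrt{c_0}\Big)^2\le2N\Big(\sum_{\zeta\in Z_j}\big|\sqrt{a_y(\zeta)}-\sqrt{a_y(0)}\big|\Big)^2 .
\]
So the same claim gives $\|c_z\|_p\le2Ns^2\gamma^2\|a\|_p$.

Each coefficient is a non-negative function of the remaining strings, so we can repeat the step on it with the next cell. After $N$ cells we have coefficients $c_\alpha(y)\ge0$ with
\[
\sum_{\alpha\preceq z}c_\alpha\le a_y(z)\le e\sum_{\alpha\preceq z}c_\alpha,\qquad\|c_\alpha\|_p\le(2Ns^2\gamma^2)^{|\alpha|}\|a\|_p .
\]
Let $J_y(z)$ be the sum over $\alpha\preceq z$ with $|\alpha|\le d$, and let $\err_y=e\sum_{|\alpha|>d}c_\alpha$. There are at most $(Ns)^t$ tuples with $|\alpha|=t$. Thus $\|\err_y\|_p\le e\sum_{t>d}(\kappa/6)^t\|a\|_p\le\kappa^{d+1}\|a\|_p$.
\end{proof}

\subsection{Mixers}

\begin{proof}[Proof of Lemma~\ref{lem:mixer}]
Let $\Lambda=4d(2d+1)$ and $\Delta=QK$. The cells are the pairs $(a,i)$, with a \emph{layer} $0\le a\le\Lambda$ and $i\in[QK]$. The matching $M_0$ has one edge from each cell of layer $a$ to each cell of layer $a+1$, where layers are taken modulo $\Lambda+1$. An edge uses a left vertex of the cell it leaves and a right vertex of the cell it enters. For $i\le K$, we identify the edge from $(\Lambda,i)$ to $(0,i)$ with the $i$-th edge $u_iv_i$ of $M^\circ$. All other edges are blue.

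A state of a cell consists of an entering edge, a leaving edge, and a label $h$. The ends of these two edges in the cell get label $h$, and its other vertices get label $0$. This is balanced, and $s=Q\Delta^2$.

Now let $x$ be balanced. For $i\le K$, assign the label $x(u_i)$ to $(\Lambda,i)$ and the label $x(v_i)$ to $(0,i)$. For $1\le t<Q$, assign $x(u_i)+t$ to both $(\Lambda,i+tK)$ and $(0,i+tK)$. Every label occurs $K$ times in layer $\Lambda$. By balance, the same is true in layer $0$.

Take $QK$ tokens, $K$ with each label. Fix label-preserving bijections $\xi_0$ and $\xi_\Lambda$ from the tokens to these two layers. For $0<a<\Lambda$, let $\xi_a$ be an independent uniform bijection from the tokens to layer $a$. A token $\tau$ travels through the cells $\xi_0(\tau),\dots,\xi_\Lambda(\tau)$. The state of a cell in $z(x)$ records the label of its token and the edges by which the token enters and leaves. The edge from $(\Lambda,i)$ to $(0,i)$ serves as the leaving edge of the former cell and the entering edge of the latter. All edges outside $M^\circ$ are flat, $M^\circ$ is labeled by $x$, and every layer carries the same tokens. This proves~(i).

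Put $\pi_a=\xi_a\xi_{a-1}^{-1}$ for $1\le a\le\Lambda$. For each $b$, the bijections $(\pi_a)_{a\ne b}$ are independent and uniform, whatever $x$ is. Let $I$ be a set of at most $d$ cells. Call $b$ \emph{free} if $I$ avoids layers $b-1$ and $b$. Any $2d+1$ values of $b$ include a free one.

Suppose that $b$ is free, and fix $(\pi_a)_{a\ne b}$. The entering and leaving edges of each cell of $I$ are now known. Its label is found by following its token away from $b$, to layer $0$ or layer $\Lambda$. So its label depends on one coordinate of $x$, and the states on $I$ depend on at most $d$ coordinates. Averaging over $(\pi_a)_{a\ne b}$ proves~(ii).

For~(iii), split $[\Lambda]$ into $4d$ intervals $W$ of length $2d+1$, and put
\[
G_W(x)=\bE\big[g(z(x))\mid(\pi_a)_{a\notin W}\big].
\]
This is a vector in an $L^2$ space that does not depend on $x$. Each summand of $g$ has a free $b\in W$, so $G_W$ has degree at most $d$ in $x$. Let $G=(4d)^{-1/2}(G_W)_W$.

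Fix $x$. A state in layer $a$ depends only on $\xi_{a-1},\xi_a,\xi_{a+1}$. So $g(z(x))$ has degree at most $3d$ in the independent variables $\xi_a$. For $W=[b_0,b_1]$, the map $g\mapsto G_W$ averages out exactly $\xi_{b_0},\dots,\xi_{b_1-1}$. Each Efron--Stein component is therefore kept by at least $d$ of the $4d$ intervals and annihilated by the others. This proves~(iii).
\end{proof}

\section{Proof of Theorem~\ref{thm:small}}\label{sec:small}

In this section $Q=k+1$. We use mixers with $K,d\le(2k)^{O(1)}$ and blow them up with $q=\lfloor n/(N\Delta)\rfloor$. By~\eqref{eq:face}, it suffices to prove the bounds for the blow-up. The theorem is trivial unless $n>(2k)^C\ln n$. So, by taking $C$ large, we may assume that $q\ge3$, and that $\kappa\le1$ for $p=1+1/\ln q$.

\subsection{The Linear Bound}

Let $M^\circ$ have $k$ red and $Q$ blue edges. Let $x^*$ make all red edges idle and put one drop at every position. This labeling is balanced and has slack $1$.

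\begin{claim}\label{clm:cert}
On any set $I$ of at most $k+1$ vertices, $x^*$ agrees with a balanced labeling of slack $0$.
\end{claim}
\begin{proof}
Suppose that $j$ drops have both ends in $I$. If $j\ge1$, then at least $k-(k+1-2j)\ge j$ red edges avoid $I$. Turn $j$ of them into steps at the positions of these $j$ drops. Make every other blue edge flat by relabeling an end outside $I$. The result is balanced and has cost $j+(k-j)=Q-1$.
\end{proof}

Take the mixer with $d=k+1$. Let $\mathcal L\times\mathcal M$ be a rectangle containing no zero of $S$. Apply Lemma~\ref{lem:nonneg} to $a=\bone_{\mathcal L}$ with $p=1+1/\ln q$.

If $M(y)\in\mathcal M$, then $a_y$ and $J_y$ vanish wherever $f$ does. So the conical junta $x\mapsto\bE J_y(z(x))$ vanishes on all labelings of slack $0$. By Claim~\ref{clm:cert}, each of its summands vanishes at $x^*$ too. Consequently,
\[
\Pr\big[(L(y,z(x^*)),M(y))\in\mathcal L\times\mathcal M\big]\le\bE\,\err_y\le\kappa^{k+2}.
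\]
This random pair always has slack $1$. Covering the support of $S$ therefore takes at least $\kappa^{-(k+2)}$ rectangles. By~\eqref{eq:gamma}, $\kappa\le(2k)^{O(1)}(\ln n)/n$. A non-negative factorization gives such a cover, so the first bound follows.

\subsection{The Semidefinite Bound}

Let $T=(400k^2)^2$, $m=2T$, and $\delta=4^{-k}/400$. Let $M^\circ$ have $k$ red edges and, for each $h\in\bZ_Q$, a group of $m$ blue edges.

\begin{lemma}\label{lem:degree}
Suppose that $G$ has degree at most $k$ and that $\|G(x)\|\le\sqrt{S(x,M^\circ)}+\delta$ for all balanced $x$. Then $\|G(x)\|\le1/4$ for some $x$ of slack $1$.
\end{lemma}

To deduce the bound, take the mixer with $d=k$. Suppose that a function $g$ of degree at most $k$ had $|\|g\|-\sqrt f|\le\delta$ everywhere. Then Lemma~\ref{lem:mixer}(iii) would give a function $G$ as in Lemma~\ref{lem:degree}, with $\|G(x)\|\ge(1-\delta)/2$ for every $x$ of slack $1$. This is impossible. Lemma~\ref{lem:psd} therefore yields
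\[
n\cdot\xcp(P_{n,k})\cdot\left(\frac{(2k)^{O(1)}\ln n}{n}\right)^{k+1}\ge\delta^2,
\]
which is the second bound of Theorem~\ref{thm:small}.

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
Given sets $D_h\subseteq[m]$, make the edges of group $h$ indexed by $D_h$ drops at position $h$. Give all other vertices label $0$. If all $D_h$ have size $t$, this labeling is balanced and has slack $t$. On these labelings, $G$ is a multilinear polynomial of degree at most $k$ in the membership indicators.

Let the $D_h$ be independent uniform $t$-sets, where $1\le t\le T$. For $\omega\in[m]^Q$ put
\[
\Gamma(t)(\omega)=\bE[G\mid\omega_h\in D_h\text{ for all }h].
\]
Then $\Gamma$ is a polynomial in $t$ of degree at most $k$. Its values are functions of a uniform $\omega$, which we measure in $L^2$. Each $\Gamma(1)(\omega)$ is a value of $G$ at slack $1$, so it suffices to show $\|\Gamma(1)\|\le1/4$.

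Let $\Gamma=\sum_I\Gamma_I$ be the Efron--Stein decomposition in $\omega$. We claim that
\begin{equation}\label{eq:bessel}
\sum_It^{|I|}\|\Gamma_I(t)\|^2\le\bE\|G\|^2\le4t .
\end{equation}
Let $\phi_I$ be the sum of $\Gamma_I(t)(\omega_I)$ over $\omega_I\in\prod_{h\in I}D_h$. The $\phi_I$ are orthogonal, and
\[
\bE\langle G,\phi_I\rangle=t^{|I|}\|\Gamma_I(t)\|^2,\qquad
\bE\|\phi_I\|^2=\Big(t\,\frac{m-t}{m-1}\Big)^{|I|}\|\Gamma_I(t)\|^2 .
\]
Expanding $\bE\|G-\sum_I\phi_I\|^2\ge0$ gives~\eqref{eq:bessel}. We now bound separately the parts $\Gamma_{\ge2}$, $\Gamma_{=0}$, and $\Gamma_{=1}$, grouped by $|I|$.

\emph{Order at least two.} By~\eqref{eq:bessel}, $\|\Gamma_{\ge2}(t)\|\le2/\sqrt t$. Comparing $t=1$ with $t=400$ by Fact~\ref{fact:markov} gives $\|\Gamma_{\ge2}(1)\|\le0.1+3200k^2/T\le0.12$.

\emph{Order zero.} We have $\Gamma_{=0}(t)=\bE G$. The right side is given by one polynomial of degree at most $k$ for all $0\le t\le m$, so $\|\Gamma_{=0}(0)\|\le\delta$. Also $\|\Gamma_{=0}(t)\|\le2\sqrt T$. Thus $\|\Gamma_{=0}(1)\|\le\delta+8k^2/\sqrt T\le0.03$.

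\emph{Order one.} By~\eqref{eq:bessel}, $\|\Gamma_{=1}(t)\|\le2$. Hence $\|\Gamma_{=1}(1)\|\le\|\Gamma_{=1}(0)\|+8k^2/T$. We use the red edges to bound the value at $0$.

Fix $h$ and $a\in[m]$. For $R\subseteq[k]$, turn the red edges in $R$ into steps at $h$. Let $D_h$ be a uniform set of size $\tau=t+|R|$, and let the other sets have size $t$. The labeling is still balanced and has slack $t$. Now $G$ is a polynomial of degree at most $k$ in the indicators of all these sets, including $R$.

For a set $E\subseteq[m]$ of size at most $k$, the difference
\[
\Pr[E\subseteq D_h\mid a\in D_h]-\Pr[E\subseteq D_h]\qquad(1\le\tau\le m)
\]
is a polynomial in $\tau$ of degree at most $|E|$ that vanishes at $\tau=m$. Applying this to each monomial of $G$ shows that, for $t\ge0$ and $1\le\tau\le m$,
\[
\bE[G\mid a\in D_h]-\bE G=(m-\tau)\,\Psi(t,\bone_R),
\]
where $\Psi$ is a polynomial of total degree at most $k-1$. Taking $R=\emptyset$ gives the polynomial identity $\Gamma_{\{h\}}(t)(a)=(m-t)\Psi(t,\bone_\emptyset)$.

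For $t=0$ and $R\ne\emptyset$ the slack is $0$, so $\|\Psi(0,\bone_R)\|\le2\delta/(m-k)$. Since $\Psi$ has degree less than $k$, we have $\sum_{R\subseteq[k]}(-1)^{|R|}\Psi(0,\bone_R)=0$. It follows that $\|\Gamma_{\{h\}}(0)(a)\|\le2^{k+2}\delta$. Therefore $\|\Gamma_{=1}(0)\|\le\sqrt{k+1}\,2^{k+2}\delta\le0.01$, and $\|\Gamma_{=1}(1)\|\le0.02$.

The three bounds add up to less than $1/4$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lp}}\label{sec:lp}

Fix a constant $Q\ge6$, and put
\[
g=15Q,\qquad d=g(Q-1),\qquad T=56Q .
\]
Call non-negative functions $a(L)$ and $b(M)$ \emph{admissible} if $a(L)b(M)=0$ whenever $S(L,M)=0$. We write $\mu(ab)$ for the mean of $a(L)b(M)$ under a distribution $\mu$. As in~\cite{Rot,JSY}, we show that a large admissible pair puts too much weight on entries of large slack.

\begin{lemma}\label{lem:main}
There is an integer $n_*=n_*(Q)$ such that the following holds for every multiple $n_1$ of $n_*$ that is sufficiently large in terms of $Q$, and for every $B\ge1$. Let $k'=BgQ+Q-1$. For some $n'\le Bn_1$, there are distributions $\mu$ and $\mu'$ on the entries of $S_{n',k'}$ of slack $1$ and $T$, respectively, such that all admissible $a,b$ satisfy
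\[
\mu(ab)\le\frac{1}{2T}\,\mu'(ab)+2\,n_1^{-(1-2/Q)^2BgQ/2}\,\|a\|_2\|b\|_2 .
\]
The norms refer to the marginals of $\mu$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lp} assuming Lemma~\ref{lem:main}]
Take $Q\ge6/\epsilon$. For $k$ bounded in terms of $Q$, the result follows from Theorem~\ref{thm:small}. So let both $k$ and $n/k$ be large in terms of $Q$.

Put $B=\lfloor(k-Q+1)/(gQ)\rfloor$, and let $n_1$ be the largest multiple of $n_*$ not exceeding $n/(2B)$. Then $n_1\ge en/k$, $BgQ\ge(1-1/Q)k$, and $n'\le n/2$. By~\eqref{eq:face} and Fact~\ref{fact:fac}, the matrix $S_{n',k'}$ is a sum of $r\le\xc(P_{n,k})$ admissible products $a^jb^j$.

We have $\sum_j(a^jb^j)^2\le S^2\le n^2$ entrywise. By Cauchy--Schwarz, $\sum_j\|a^j\|_2\|b^j\|_2\le n\sqrt r$. Summing the lemma over $j$ gives
\[
1\le\tfrac12+2n\sqrt r\;n_1^{-(1-2/Q)^2BgQ/2}.
\]
For large $k$ we have $16n^2\le(en/k)^{k/Q}$. Hence $r\ge(en/k)^{(1-6/Q)k}\ge\binom nk^{1-\epsilon}$.
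\end{proof}

It remains to prove Lemma~\ref{lem:main}. We first treat one block and then combine $B$ of them.

\subsection{One Block}

Let $M^\circ$ have $gQ+Q-1$ red edges and, for each position, a group of $m$ blue edges. Define a random labeling $x_t$ as follows.
\begin{itemize}
\item The red edges are steps in a fixed way, with $g$ at position $0$ and $g+1$ at every other position.
\item In group $0$, a uniform set of $t$ edges are drops at $0$. Independently, in each group $h\ne0$, a uniform set of $t+1$ edges are drops at $h$. All other blue edges are labeled $(0,0)$.
\end{itemize}
This labeling is balanced and has slack $t$.

\begin{claim}\label{clm:growth}
For a large enough constant $m$, every conical $d$-junta $J$ that vanishes on the balanced labelings of slack $0$ satisfies $\bE J(x_1)\le\frac5{T^2}\bE J(x_T)$.
\end{claim}
\begin{proof}
By splitting $J$ into summands, we may assume that it is the indicator of prescribed labels on both ends of at most $d$ edges. We may also assume that some outcome of $x_1$ satisfies it. Suppose that it prescribes $j_h$ drops at $h$, and let $j=\sum_hj_h$. Then $j_0\le1$, and $j_h\le2$ for all $h$.

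We show that $j\ge2$. Suppose not. If $j_0=0$, keep the red edges and use exactly one drop at each position other than $0$. If $j_0=1$, note that $(g+1)(Q-1)>d$ steps lie at non-zero positions. So one of them, say at $h$, is unconstrained. Move it to position $0$, and use exactly one drop at each position other than $h$. For $m>d$, both constructions can be made to agree with the prescribed labels. Both give a balanced labeling of slack $0$, which is a contradiction.

Write $(t)_j$ for the falling factorial. As $m\to\infty$, for $t\in\{1,T\}$ and uniformly over the prescriptions,
\[
\bE J(x_t)=(1+o(1))\,m^{-j}\,(t)_{j_0}\prod_{h\ne0}(t+1)_{j_h}.
\]
The ratio of the values at $t=T$ and $t=1$ is at least $(1-o(1))(T/2)^j\ge T^2/5$.
\end{proof}

Fix this $m$, take the mixer for $M^\circ$ and $d$, and put $n_*=N\Delta$. Let $n_1=qn_*$ be large.

\begin{claim}\label{clm:block}
There are distributions $\mu_1$ and $\mu_T$ on the entries of $S_{n_1,gQ+Q-1}$ with the following properties. Each $\mu_t$ is uniform on one orbit under permutations of $U$ and of $V$. Its pairs have the same numbers of steps and drops at each position as $x_t$, and their other edges are flat. All admissible $a,b$ satisfy
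\[
\mu_1(ab)\le\frac{14}{T^2}\,\mu_T(ab)+n_1^{Q-d/2}\|a\|_2\|b\|_2,
\]
where the norms refer to the marginals of $\mu_1$.
\end{claim}
\begin{proof}
Let $\nu_t$ be the law of $(L(y,z(x_t)),M(y))$. Apply Lemma~\ref{lem:nonneg} with $p=2$. Here $\kappa=O(n_1^{-1/2})$, so $\kappa^{d+1}\le n_1^{-d/2}$ for large $n_1$. If $b(M(y))>0$, then $J_y$ vanishes wherever $f$ does, and Claim~\ref{clm:growth} applies to $x\mapsto\bE J_y(z(x))$. Since $5e<14$, we get
\begin{equation}\label{eq:nu}
\nu_1(ab)\le\frac{14}{T^2}\,\nu_T(ab)+n_1^{-d/2}\|a(\ell)\|_2\,\|b(M(y))\|_2 .
\end{equation}
By averaging and Cauchy--Schwarz, \eqref{eq:nu} remains true after we apply uniform permutations of $U$ and $V$ to all the distributions in it.

By Lemma~\ref{lem:mixer}(i), the histogram has the same law under $\nu_1$ and $\nu_T$. Choose a histogram of probability $\rho\ge n_1^{-Q}$. Let $\mu_t$ be the permuted $\nu_t$ conditioned on this histogram. The number of edges with each color and pair of labels is then fixed, so $\mu_t$ is uniform on an orbit.

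Set $a$ to zero on all other histograms. The two norms in the permuted form of~\eqref{eq:nu} are then at most the norms under the marginals of $\mu_1$. Dividing by $\rho$ finishes the proof.
\end{proof}

\subsection{Generating the Distributions}

Given $(L,M)\sim\mu_1$, form a \emph{core} $H$ from the $2Q-1$ drops and one uniformly chosen step at each non-zero position. We regard the labels of these $3Q-2$ edges as part of $H$. The triple $(H,L,M)$ is uniform on an orbit. So $H$ is uniform on its possible values given $L$, and also given $M$. There are at most $n_1^{6Q}$ cores. Hence, for non-negative $a$ and $b$,
\begin{equation}\label{eq:core}
\bE[a\mid H,M]\le n_1^{6Q}\,\bE[a\mid M],\qquad\bE[b\mid H,L]\le n_1^{6Q}\,\bE[b\mid L].
\end{equation}
Removing $H$ leaves a pair with $n_0=n_1-(3Q-2)$ vertices on each side. This pair is balanced, has $gQ$ red edges, and has cost $0$. Given $H$, it is uniform on an orbit. Call its law $\sigma$.

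Let $n'=Bn_0+3Q-2$. To generate $\mu$, first choose a uniform \emph{layout} $\Pi$. It consists of a core $H$ in $G_{n'}$ and an ordered partition of the other vertices into $B$ blocks with $n_0$ vertices on each side. Then place independent pairs $(L_i,M_i)\sim\sigma$ on the blocks. The resulting pair $(L,M)$ has slack $1$.

Let $C_i$ be the union of block $i$ and the vertices of $H$. Given the other blocks and their contents, the pair on $C_i$ has law $\mu_1$, and $H$ is its random core. Replacing this pair by a sample of $\mu_T$ gives an entry of slack $T$. The law of that entry does not depend on $i$, and we call it $\mu'$.

Fix admissible $a,b$. We use the hybrid conditioning from the direct sum theorem for information cost~\cite{BBCR}. For $0\le i\le B$, let $a_i$ and $b_i$ be the conditional expectations of $a(L)$ and $b(M)$ given
\[
\Pi,\ M_1,\dots,M_i,\ L_{i+1},\dots,L_B .
\]
Given these data, $L$ and $M$ are independent. Note that $a_0=a$ and $b_B=b$. For $1\le i\le B$ define
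\[
\iota_i=\frac{a_{i-1}\,b_i}{a_i\,b_{i-1}} .
\]
This is well defined and positive wherever its numerator is positive, in particular wherever $ab>0$. Call block $i$ \emph{good} if $\iota_i\le\Theta$, where
\[
\Theta:=n_1^{\,d-15Q}=n_1^{(1-2/Q)gQ}.
\]

\subsection{Contributions of Good Blocks}

\begin{claim}\label{clm:good}
For each $i$, we have $\bE[ab\,\bone_{i\text{ is good}}]\le\frac{14}{T^2}\mu'(ab)+7n_1^{-Q/2}\mu(ab)$.
\end{claim}
\begin{proof}
Condition on the vertex sets of the other blocks, on $M_1,\dots,M_{i-1}$, and on $L_{i+1},\dots,L_B$. Outside $C_i$, the labeling and the matching are now independent. Averaging over them turns $a$ and $b$ into functions $a'$ and $b'$ of a labeling $L'$ and a matching $M'$ of $C_i$. The outside edges have cost $0$, so $a',b'$ are admissible. Moreover,
\[
a_{i-1}=a',\qquad b_i=b',\qquad a_i=\bE[a'\mid H,M'],\qquad b_{i-1}=\bE[b'\mid H,L'].
\]
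Under this conditioning, the left side of the claim becomes $\bE[a'b'\,\bone_{i\text{ is good}}]$.

Put $\alpha(L')=a'(L')/\bE[b'\mid L']$ and $\beta(M')=b'(M')/\bE[a'\mid M']$, with expectations under $\mu_1$. By~\eqref{eq:core}, a good block has $\alpha\beta\le n_1^{12Q}\Theta$.

For $j\in\bZ$, let $a^{(j)}$ equal $a'$ where $2^j\le\alpha<2^{j+1}$, and zero elsewhere. Define $b^{(j)}$ from $\beta$ in the same way. Then
\[
\|a^{(j)}\|_2^2\le2^{j+1}\mu_1(a^{(j)}b'),\qquad\|b^{(j)}\|_2^2\le2^{j+1}\mu_1(a'b^{(j)}).
\]
By Cauchy--Schwarz, for every integer $v$,
\[
\sum_{j+j'=v}\|a^{(j)}\|_2\|b^{(j')}\|_2\le2^{v/2+1}\mu_1(a'b').
\]
Apply Claim~\ref{clm:block} to all pairs $a^{(j)},b^{(j')}$ with $2^{j+j'}\le n_1^{12Q}\Theta$, and sum the geometric series in $v$. We obtain
\[
\bE[a'b'\,\bone_{i\text{ is good}}]\le\frac{14}{T^2}\mu_T(a'b')+7\,n_1^{Q-d/2}\,n_1^{6Q}\sqrt\Theta\ \mu_1(a'b').
\]
The last coefficient equals $7n_1^{-Q/2}$. It remains to average over the conditioning.
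\end{proof}

\subsection{Many Blocks Are Good}

For a layout $\Pi$, put $\rho=\bE[ab\mid\Pi]$. Let $\|a\|_\Pi$ and $\|b\|_\Pi$ be the conditional $L^2$ norms. Call $\Pi$ \emph{small} if $\rho\le\eta\|a\|_\Pi\|b\|_\Pi$, where $\eta=\Theta^{-(1-2/Q)B/2}$. By Cauchy--Schwarz, small layouts contribute at most $\eta\|a\|_2\|b\|_2$ to $\mu(ab)$.

\begin{claim}\label{clm:many}
If $\Pi$ is not small, then $\frac1B\sum_i\bE[ab\,\bone_{i\text{ is good}}\mid\Pi]\ge\rho/Q$.
\end{claim}
\begin{proof}
Condition on $\Pi$, and let $\bE^*$ denote expectation with density $ab/\rho$. The product $\prod_i\iota_i$ telescopes to $(a/b_0)(b/a_B)$. Since $b_0=\bE[b\mid L]$ and $a_B=\bE[a\mid M]$,
\[
\bE^*[a/b_0]\le\|a\|_\Pi^2/\rho,\qquad\bE^*[b/a_B]\le\|b\|_\Pi^2/\rho .
\]
Jensen's inequality now gives $\sum_i\bE^*\ln\iota_i\le(1-2/Q)B\ln\Theta$.

Next we bound the negative parts. The conditional mean of $ab$ given $M_1,\dots,M_i,L_i,\dots,L_B$ is $a_{i-1}b_i$. Hence $\bE^*[a_i/a_{i-1}]\le\bE[a_ib_i]/\rho=1$, and similarly $\bE^*[b_{i-1}/b_i]\le1$. The negative part of $\ln\iota_i$ is at most the sum of these two ratios. For large $n_1$ we conclude that
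\[
\frac1B\sum_i\bE^*\max\{0,\ln\iota_i\}\le(1-2/Q)\ln\Theta+2\le(1-1/Q)\ln\Theta .
\]
By Markov's inequality, a uniform block is good with probability at least $1/Q$ under $\bE^*$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Take $n_1$ so large that $7n_1^{-Q/2}\le1/(2Q)$. Claims~\ref{clm:good} and~\ref{clm:many} give
\[
\frac1Q\big(\mu(ab)-\eta\|a\|_2\|b\|_2\big)\le\frac{14}{T^2}\,\mu'(ab)+\frac1{2Q}\,\mu(ab).
\]
Since $T=56Q$, this rearranges to the assertion.
\end{proof}

\section{Proof of Theorem~\ref{thm:sdp}}\label{sec:sdp}

Here $Q=2$, and we use a system whose cells have constant size. There is a constant $0<\eta\le1$ such that for every large odd $N$, some $4$-regular graph on $N$ vertices has $|\partial W|\ge\eta|W|$ for all $|W|\le N/2$~\cite{Bol}. Here $\partial W$ is the set of edges leaving the vertex set $W$. Orient this graph along an Euler tour.

Each vertex becomes a cell with $\Delta=3$. Each arc becomes a blue edge of $M_0$, from a left vertex of its tail cell to a right vertex of its head cell. The two remaining vertices of each cell are joined by a red edge. A state labels the four blue ends in the cell with an odd number of ones. The numbers of ones on the two sides then differ by exactly one. We give the ends of the red edge distinct labels so as to restore balance. Thus $s=8$, there are $N$ red edges, and
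\[
f(z)=\tfrac12\big(\#\{\text{arcs whose ends have different labels}\}-1\big)\le N .
\]

\begin{claim}\label{clm:tseitin}
Let $N$ be large and $d=\lfloor\eta N/40\rfloor$. No function $g$ of degree at most $d$ satisfies $|\|g\|-\sqrt f|\le2^{-N}$ on all of $Z$.
\end{claim}
\begin{proof}
We use the functional of Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch}. Let $w$ assign a bit to each arc, and put $\chi_F(w)=(-1)^{\sum_{e\in F}w_e}$. Define $\pE\chi_F=(-1)^{|W|}$ if $F=\partial W$ with $|W|<N/2$, and $\pE\chi_F=0$ if $F$ is not a cut. Extend $\pE$ linearly. There are fewer than $2^N$ cuts, so Parseval's identity gives $|\pE\phi|\le2^{N/2}\max|\phi|$.

A cut with fewer than $\eta N/4$ edges has a side of size less than $N/4$. Therefore
\begin{equation}\label{eq:mult}
\pE[\chi_F\chi_{F'}]=\pE\chi_F\cdot\pE\chi_{F'}\qquad\text{if $F$ is a cut and }|F|,|F'|<\eta N/4 .
\end{equation}
Group the sets of fewer than $\eta N/8$ edges into classes modulo cuts. Across classes, $\pE[\chi_F\chi_{F'}]=0$. Within the class of $F_0$, \eqref{eq:mult} gives $\pE[\chi_F\chi_{F'}]=\pE[\chi_F\chi_{F_0}]\,\pE[\chi_{F'}\chi_{F_0}]$. So $\pE$ is non-negative on squares of polynomials of degree less than $\eta N/8$.

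Let $z_v(w)$ be the state given by the four bits at $v$ if their sum is odd, and a fixed state otherwise. Then $g(z(w))$ has degree at most $4d<\eta N/8$ in $w$. Hence $\pE\|g(z(w))\|^2\ge0$.

Let $\phi$ indicate that the ends of an arc $uv$ have different labels under $z(w)$. It depends on at most eight bits, and $\phi\,(1-\chi_{\partial u})(1-\chi_{\partial v})=0$. By~\eqref{eq:mult}, applying $\pE$ to this identity gives $4\pE\phi=0$. Thus $\pE f(z(w))=-1/2$.

It follows that $\max|\|g\|^2-f|\ge2^{-N/2-1}$. Since $f\le N$, this proves the claim for large $N$.
\end{proof}

Combine Claim~\ref{clm:tseitin} with Lemma~\ref{lem:psd}, in which $u\ge\eta/40$. There is a constant $q_0\ge3$ such that for all $q\ge q_0$ and all large odd $N$, every psd factorization of $S_{3qN,N}$ has order
\begin{equation}\label{eq:final}
r\ \ge\ \frac{4^{-N}}{3qN}\left(\frac{q}{O(\ln q)}\right)^{d+1}\ \ge\ q^{\eta N/100}.
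\end{equation}

Let $k\le n/2$ exceed a sufficiently large constant. Let $N$ be the largest odd integer not exceeding $\min\{k,n/(6q_0)\}$, and put $q=\lfloor n/(6N)\rfloor$. Then $N=\Omega(k)$, $\ln q=\Omega(\ln(en/k))$, and $3qN\le n/2$. So \eqref{eq:face} and~\eqref{eq:final} give $\xcp(P_{n,k})\ge(en/k)^{\Omega(k)}\ge\binom nk^{\Omega(1)}$.

For bounded $k$ we use the bound $\xcp(P)\ge\dim P+1$, valid for all polytopes of positive dimension~\cite{GRT}. Since $P_{n,k}$ has a bipartite matching polytope of dimension $(n-1)^2$ as a face, $\xcp(P_{n,k})\ge n\ge\binom nk^{1/k}$.

Finally, for odd $N$ the matrix $S_{3qN,N}$ is also part of a slack matrix of $P_{G_{3qN}}$. This polytope is a face of $P_{G_n}$ whenever $3qN\le n$. Taking $q=q_0$ and $N=\Theta(n)$ in~\eqref{eq:final} gives $\xcp(P_{G_n})=2^{\Omega(n)}$.\qed

\end{document}
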